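\documentclass[a4paper,12pt,reqno,oneside]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{maintheorem}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{Int}

\def\x{\times}
\def\but{\setminus}
\def\R{\mathbb{R}}

\begin{document}

\title{Complements of cell-like sets. Splitting and shrinking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complement of any cell-like compactum in an $n$-manifold, $n\ge4$, is homeomorphic to
the complement of an arc.
Combined with a known result in dimension three, this settles a problem from Daverman's 1990 list:
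every cell-like subset of $\R^n$ has the same complement as some arc if and only if $n\ne3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a nonempty compact subset of a topological $n$-manifold $M$ without boundary.
One calls $X$ {\it cell-like} if it is null-homotopic in each of its neighborhoods,%
\footnote{Equivalently, each neighborhood of $X$ contains a smaller one which is null-homotopic in it;
equivalently, $X$ has the shape of a point.
In particular, the property does not depend on the embedding.}
and {\it cellular} if it is the intersection of a sequence of $n$-balls, each lying in the interior of
the previous one.
Cellular sets were introduced by M. Brown \cite{Br} and cell-like sets by R. C. Lacher; for the general theory
see \cite{La}, \cite{D1}.
A cellular set has the same complement as a point.
A cell-like set need not, even if it is an arc.
The following problem, which appears in R. J. Daverman's list \cite{D2}, asks whether arcs account for
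all the complements that occur.

\begin{problem}\label{prob}
Given a cell-like subset $X$ of $\R^n$, is there an arc $\alpha\subset\R^n$ such that $\R^n\but\alpha$ is
homeomorphic to $\R^n\but X$?
\end{problem}

As noted in \cite{D2}, S. Nowak \cite{No} obtained, for $n\ge6$, a one-dimensional compactum with the same
complement as $X$.
F. D. Ancel and C. R. Guilbault \cite{AG1} proved that every compact contractible $n$-manifold, $n\ge5$, has
a wild arc as a spine, which gives an affirmative answer when $X$ is such a manifold with bicollared boundary.
For some compact $4$-manifolds, including Mazur's, see \cite{AG2}.
In these results on compact manifolds the end of the complement has a collar.
For a general cell-like set the fundamental group of the end need not even be semistable.

\begin{maintheorem}\label{thA}
If $X$ is a cell-like subset of an $n$-manifold $M$, $n\ge4$, then there is an arc $\alpha\subset M$ such that
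$M\but\alpha$ is homeomorphic to $M\but X$.
\end{maintheorem}

A more precise statement is Theorem \ref{shrinking}.
For $n\le2$ cell-like sets are cellular.
For $n=3$ a theorem of T. Knoblauch \cite{Kn} implies that the Whitehead continuum is a counterexample
(see \S\ref{three}).
Thus we get

\begin{maintheorem}\label{thB}
The answer to Problem \ref{prob} is affirmative for all $X$ if and only if $n\ne3$.
\end{maintheorem}

By a {\it generalized $n$-manifold} we mean a Euclidean neighborhood retract with the local homology groups
of $\R^n$.
The quotients $\R^n/\alpha$, where $\alpha$ is an arc, are among the oldest examples \cite{AC}.
It turns out that they exhaust the isolated singularities.

\begin{corollary}\label{cor} Let $n\ge4$.

(a) Every generalized $n$-manifold with finitely many non-manifold points is obtained from an $n$-manifold
by collapsing finitely many disjoint arcs to points.

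(b) A noncompact $n$-manifold is homeomorphic to the complement of an arc in $S^n$ if and only if its
one-point compactification is a generalized $n$-manifold homotopy equivalent to $S^n$.
\end{corollary}

The proof of Theorem \ref{thA} has two parts.
In \S\ref{split} we replace $X$, without changing its complement, by a set which a hypersurface cuts into
two cellular halves with cell-like intersection.
This is the main part of the argument, and it uses only elementary PL topology, also for $n=4$.
In \S\ref{shrink} we pull the halves apart by inserting a collar, and collapse each half and each intermediate
level to a point.
The idea of this second part comes from Ancel and Guilbault \cite{AG1}, and it relies on the classical
shrinking theorems.

\section{Splitting of cell-like sets}\label{split}

In this section $M$ is a PL $n$-manifold, $n\ge4$, and $m=n-2$.
Submanifolds and isotopies are PL; for general position, regular neighborhoods and handles see \cite{RS}.
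We often use that in dimensions $\ge4$ two embeddings of a finite graph which are homotopic relative to
the boundary of the ambient manifold are ambient isotopic relative to the boundary.
The first lemma is well known.

\begin{lemma}\label{spine}
A cell-like set $X\subset M$ has arbitrarily small neighborhoods that are regular neighborhoods of connected
$m$-dimensional polyhedra.
\end{lemma}

\begin{proof}
Let $O$ be a small neighborhood of $X$ which is a compact connected triangulated $n$-manifold.
Let $K$ be its $m$-skeleton and $J$ the dual $1$-skeleton.
Pick a connected open neighborhood $O'\subset\Int O$ of $X$ which is null-homotopic in $O$.
By Alexander duality $O'\but X$ is nonempty and connected.
So, after subdividing $J$, we can move its vertices off $X$ within $O'$ and replace the edges that meet $X$ by
paths in $O'\but X$.
This does not change the homotopy class of $J\to O$ relative to $\partial O$.
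Hence some homeomorphism $h$ of $O$ takes $J$ off $X$.
Then $X$ lies in a regular neighborhood of $h(K)$ in $O$, and a small regular neighborhood of the latter in $M$
is as required.
\end{proof}

Let $\Sigma\subset M$ be a closed hypersurface which divides $M$ into $n$-manifolds $M_-$ and $M_+$ with common
boundary $\Sigma$.
For $Z\subset M$ we write $Z_\pm=Z\cap M_\pm$ and $Z_0=Z\cap\Sigma$.

Let $N$ and $V\subset\Int N$ be compact connected $n$-submanifolds of $M$ whose boundaries are transverse
to $\Sigma$.
We call the pair $(N,V)$ {\it admissible} if
\begin{enumerate}
\item[(A1)] $V_-$ is a (possibly empty) disjoint union of $m$-handles $D^m\x D^2$, attached to $V_+$ along
$V_0$, which is the union of the sets $\partial D^m\x D^2$;
\item[(A2)] $N_0$ and $N_+$ are nonempty and connected, and $\pi_1(N_0)\to\pi_1(N_+)$ is onto;
\item[(A3)] if $n=4$, then $N_+$ is obtained from a collar on $N_0$ by attaching handles of index $\ge2$.
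\end{enumerate}
Note that $V_+$ is connected, since $m\ge2$.

Let $K\subset\Int N$ be a finite connected $m$-dimensional simplicial complex whose open simplexes are locally
flat, and let $L$ be its $(m-1)$-skeleton.
We call $K$ {\it tidy} if
\begin{enumerate}
\item[(T1)] $L$ lies in $\Int N_+$ and is null-homotopic there;
\item[(T2)] $K$ is transverse to $\Sigma$, and $K_-$ is a disjoint union of $m$-disks, each lying in
the interior of an $m$-simplex;
\item[(T3)] the boundary of each of these disks is null-homotopic in $N_0$.
\end{enumerate}

By {\it moving} $K$ we mean applying to it an ambient isotopy with support in $\Int N$.
It is sometimes easier to describe the inverse isotopy, applied to $\Sigma$.
Namely, let $E\subset M_+\cap\Int N$ be an arc which meets $\Sigma$ in one endpoint, or a $2$-disk which meets
$\Sigma$ in a boundary arc.
A small regular neighborhood of $E$ in $M_+$ is an $n$-ball meeting $\Sigma$ in a face.
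Transferring this ball from $M_+$ to $M_-$ changes $\Sigma$ by an ambient isotopy; we call this
{\it pushing across $E$}.
If $E$ misses $L$, then (T1) is preserved, because the new $N_+$ is a deformation retract of the old one.
If $E$ is an arc which meets $K$ only in its other endpoint, and that endpoint is interior to an $m$-simplex,
we speak of a {\it finger move}.
A finger move adds one disk to $K_-$.
The boundary of this disk lies in an $(n-1)$-ball in $N_0$, so tidiness is preserved.

\begin{lemma}\label{tidy}
Let $(N,V)$ be admissible, and suppose that $K$ lies in $\Int V$ and is null-homotopic in $V$.
Then $K$ can be moved to a tidy position.
\end{lemma}

\begin{proof}
{\it Step 1.}
Let $C$ be the union of the cocores $0\x D^2$ of the handles in (A1).
Let $F\colon K\x I\to\Int V$ be a general position homotopy from the inclusion to a constant map with value
outside $C$.
Then $F(L\x I)$ meets $C$ transversely in finitely many points.
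The preimage of each of them is an interior point of $\tau\x I$ for some $(m-1)$-simplex $\tau$.
The singular set of $F|_{L\x[0,1)}$ has dimension at most $2m-n=m-2$, and so does the set where this map is
not locally flat.
Hence the preimages can be joined to $L\x0$ by disjoint arcs, running in the prisms $\tau\x I$, along which
$F(L\x I)$ is a single locally flat sheet.
Pipe $C$ along the images of these arcs and off the edge $L$ of the sheet.
This ambient isotopy makes $C$ disjoint from $F(L\x I)$.

Apply its inverse to $K$ and $F$, make $K$ transverse to $C$, and expand a thin tubular neighborhood of $C$
so that it fills $V_-$.
Now $K_-$ consists of finitely many disks of the form $D^m\x pt$, lying in the interiors of $m$-simplexes,
and $F$ is a null-homotopy of the map of pairs $(K,L)\to(V,V_+)$.
Thus (T1) and (T2) hold, and each $m$-simplex $\sigma$ represents the trivial element of $\pi_m(V,V_+)$.

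\smallskip
{\it Step 2.}
We claim that, after moving the interior of $\sigma$ so as to create some more disks of the same kind,
the disks of $\sigma_-$ can be paired off by disjoint arcs in $\sigma_+$ with the following properties.
The two disks of a pair lie in the same handle and have opposite orientations; and the arc which joins them
is homotopic in $V_+$, relative to its endpoints, to a path in the attaching region $\partial D^m\x D^2$ of
that handle.

Fix points $b\in\partial\sigma$ and $*\in\partial D^m$, and for each handle $H$ a path in $V_+$ from $b$
to the disk $*\x D^2\subset H$.
The group $\pi_m(V,V_+,b)$ has a presentation with generators $g\cdot H$, where $g\in\pi_1(V_+,b)$, and
relations
\[uvu^{-1}=\partial(u)\cdot v\]
for all generators $u$, $v$.
For $m=2$ this is J. H. C. Whitehead's theorem on free crossed modules \cite[\S16]{Wh}, with $\partial$ denoting
the boundary homomorphism.
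For $m>2$ we put $\partial(u)=1$, and it follows from the relative Hurewicz theorem.

Join $b$ to the points $*\x pt$ of the disks of $\sigma_-$ by arcs in $\sigma_+$ which meet only at $b$.
Each disk with its arc determines a generator or the inverse of a generator.
Taken in the order in which the arcs leave $b$ (in any order if $m>2$), these letters form a word which
represents the class of $\sigma$.
Since this class is trivial, the word can be reduced to the empty word by finitely many operations of
three kinds, which we realize as follows.
\begin{itemize}
\item {\it Transposing two adjacent letters according to a relation.}
We reroute the arc of one of the two disks around the other disk.
\item {\it Inserting two adjacent inverse letters $(g\cdot H)^{\pm1}$.}
We take a small disk in $\sigma_+$ near $b$, between the appropriate arcs.
We drag it along a path in $V_+$, which misses the rest of $K$ and whose class is prescribed by $g$, and then
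through the cocore of $H$.
This creates two new disks, whose arcs run side by side along the path.
\item {\it Deleting two adjacent inverse letters.}
We declare the two disks to be a pair, and join them by the union of their arcs, pushed off $b$.
This arc has the required property.
A regular neighborhood in $\sigma$ of the two disks and the arc is a disk whose boundary is null-homotopic
in $V_+$.
We keep all later arcs and moves away from it, and may otherwise disregard it, since the class of a later arc
does not depend on the side on which the arc passes it.
\end{itemize}
When the word is empty, all disks are paired off.

\smallskip
{\it Step 3.}
Let $\lambda_i$ be the arcs obtained in Step 2 for all the $m$-simplexes.
Each $\lambda_i$ is homotopic in $N_+$ to a path $\mu_i$ in the corresponding attaching region.
We may assume that the $\mu_i$ are disjoint arcs which meet $K$ only in their endpoints.
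Since $n\ge4$, the family $\{\lambda_i\}$ is ambient isotopic in $N_+$, relative to the boundary, to the family
obtained by pushing the interiors of the $\mu_i$ slightly into $N_+$.
Therefore the circles $\lambda_i\cup\mu_i$ bound disjoint embedded disks $\Delta_i\subset N_+$ with
$\Delta_i\cap\Sigma=\mu_i$.
In general position $\Delta_i$ meets $K$ in $\lambda_i$ and in finitely many other points, interior to
$m$-simplexes.

Push across all the $\Delta_i$.
Each of the isolated intersection points gives a new disk of $K_-$, whose boundary lies in an $(n-1)$-ball
in $N_0$.
The two disks of each pair merge into one disk.
Its boundary is the connected sum along $\mu_i$ of two oppositely oriented spheres $\partial D^m\x pt$.
So it has degree zero in $\partial D^m\x D^2$, and is null-homotopic there.
Thus $K$ is now tidy.
\end{proof}

The intersection of a tidy complex with $\Sigma$ is usually disconnected.
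The next lemma connects it, without enlarging the regular neighborhood of the complex up to isotopy.

\begin{lemma}\label{curtain}
Let $(N,V)$ be admissible and let $K\subset\Int N$ be tidy.
Then $K$ can be moved to a position where it has regular neighborhoods $N'\subset\Int N$ and $V'\subset\Int N'$
such that
\begin{enumerate}
\item $(N',V')$ is admissible;
\item $N'_0$ is null-homotopic in $N_0$;
\item each of $N'_-$ and $N'_+$ collapses to a polyhedron of dimension $\le n-3$;
\item if $n=4$, then $N'_0$ embeds in $\R^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By finger moves we arrange that every $m$-simplex of $K$ meets $\Sigma$.
After some further moves, which keep $K$ tidy and preserve this property, we will choose a regular neighborhood
$V'$ of $K$ meeting $M_\pm$ and $\Sigma$ in regular neighborhoods of $K_\pm$ and $K_0$.
Then (A1) holds for $V'$ by (T2).

We will also construct a {\it curtain} for $V'$.
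This means the following.
There is a finite graph $\Lambda\subset(\partial V')_+$, which meets $\Sigma$ only in vertices of degree one.
The curtain is an embedded copy $E\subset M_+\cap\Int N$ of the cylinder $\Lambda\x I$, with the segments $x\x I$
for $x\in\Lambda_0$ collapsed to points, such that $E\cap V'$ is its top $\Lambda\x1=\Lambda$ and $E_0$ is its
bottom $\Lambda\x0$.

Given a curtain, let $N'$ be a small regular neighborhood of $V'\cup E$ which respects $\Sigma$.
Since $V'\cup E$ collapses to $V'$, the manifold $N'$ is a regular neighborhood of $K$.
Next, $N'_-$ collapses to $V'_-\cup E_0$, which consists of disjoint balls and a graph attached to them at finitely
many points; so $N'_-$ collapses to a graph.
Also $N'_+$ collapses to $V'_+\cup E$, hence to the connected polyhedron $K_+$.
The latter collapses to dimension $m-1$, because each $m$-simplex has been punctured.
This proves (3).
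Finally, $N'_0$ is a regular neighborhood of $V'_0\cup E_0$ in $\Sigma$.
For $n=4$ it is a regular neighborhood of a graph, and is orientable if (2) holds; so (4) follows from (2).

It remains to find a curtain for which $V'_0\cup E_0$ is connected and null-homotopic in $N_0$, and
for which (A2) and (A3) hold.

\smallskip
{\it The case $n\ge5$.}
By a {\it lasso} we mean a loop in $N_+\but K$ which runs from the basepoint in $N_0\but K$ along some tail
towards an $m$-simplex, goes around it along a small meridian and returns.
Lassos generate the kernel of $\pi_1(N_+\but K)\to\pi_1(N_+)$.
The composition $\pi_1(N_0\but K)\to\pi_1(N_0)\to\pi_1(N_+)$ is onto, and $\pi_1(N_+\but K)$ is finitely
generated.
So $\pi_1(N_+\but K)$ is generated by the image of $\pi_1(N_0\but K)$ together with finitely many lassos.
Perform finger moves along their tails.
This removes from $N_+\but K$ neighborhoods of some arcs, which does not change its fundamental group,
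and it makes these lassos homotopic into $N_0\but K$.
Hence we may assume that
\begin{equation}\label{onto}
\pi_1(N_0\but K)\to\pi_1(N_+\but K)\quad\text{is onto.}
\end{equation}
It follows that
\begin{equation}\label{ker}
\ker\big[\pi_1(N_0\but K)\to\pi_1(N_+\but K)\big]\to\ker\big[\pi_1(N_0)\to\pi_1(N_+)\big]
\quad\text{is onto.}
\end{equation}
Indeed, lift an element of the second kernel to some $y\in\pi_1(N_0\but K)$.
The image of $y$ in $\pi_1(N_+\but K)$ is a product of lassos.
Since each $m$-simplex meets $\Sigma$, each lasso is conjugate to a meridian of $K_0$ in $N_0$.
So by \eqref{onto} $y$ has the same image as some product $z$ of conjugates of such meridians in
$\pi_1(N_0\but K)$.
Then $yz^{-1}$ is a lift of the given element which lies in the first kernel.

Let $V'$ be a thin regular neighborhood of $K$, and let $Y$ be the closure of $N_+\but V'$.
Since $K$ has codimension two, we can find disjoint arcs $\lambda_1,\dots,\lambda_l$ in $(\partial V')_+$, with
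endpoints in $V'_0$, such that $\lambda_1,\dots,\lambda_k$ join the components of $V'_0$ in the pattern of a tree
and $V'_0\cup\lambda_1\cup\dots\cup\lambda_l$ carries $\pi_1(V'_+)$.
By \eqref{onto} each $\lambda_i$ is homotopic in $Y$, relative to its endpoints, to a path $\mu_i$ in $Y_0$.

For $i>k$ the path $\mu_i$ closes up to a loop by means of $V'_0$ and $\mu_1,\dots,\mu_k$.
This loop is homotopic in $N_+$ to a loop in $V'_+$.
Since $m\ge3$, the homomorphism $\pi_1(L)\to\pi_1(V'_+)$ is onto, so by (T1) the loop is null-homotopic in $N_+$.
By \eqref{ker} we can alter $\mu_i$, without changing its class in $Y$, so that the loop becomes null-homotopic
in $N_0$.

As $n\ge5$, in general position the $\mu_i$ are disjoint arcs and the homotopies between the $\lambda_i$ and
the $\mu_i$ are disjoint properly embedded disks in $Y$.
Their union $E$ is a curtain.
The polyhedron $V'_0\cup E_0$ is homotopy equivalent to the wedge of the spheres of $K_0$ and the $l-k$ loops just
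considered.
All of these are null-homotopic in $N_0$, so $V'_0\cup E_0$ is too.
Condition (A2) holds by the choice of the $\lambda_i$.

\smallskip
{\it The case $n=4$.}
Here disks are not embedded by general position, and we use (A3) instead.
We may work smoothly.
Let $R=N_0\x[0,1]$ be the collar from (A3), where $N_0\x0=N_0$; we refer to the second coordinate as the height.

By (T1) the graph $L$ can be moved within $\Int N_+$ into $B\x\frac12$, where $B$ is a $3$-ball in $\Int N_0$.
So we may assume that a regular neighborhood $T$ of $L$, which meets $K$ in a regular neighborhood of $L$,
has the form $Q\x[\frac13,\frac23]$, where $Q\subset B$ is a handlebody.
The link $K\cap\partial T$ can be moved off a spine of $Q\x\frac23$, and hence into $\Int Q\x\frac13$.
By transversality to the cocores we may also assume that $K$ misses the $3$- and $4$-handles of $N_+$ and meets
its $2$-handles in parallel copies of their cores.
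Then the closure $S$ of $(K\cap R)\but T$ is a compact surface.
We may assume that the height is a Morse function on $S$, with no critical points on $\partial S$.

Each interior local minimum of the height on $S$ can be joined to $N_0$ by a descending arc which otherwise
misses $K\cup T$.
The finger move along this arc replaces the minimum by a descending tube.
So we may assume that there are no interior local minima.

Let $V'$ be the union of $T$ and a thin tubular neighborhood of the rest of $K$, and let $Y$ be the closure of
$R\but V'$.
Let us follow the part of $Y$ below a given height as the height increases.
A critical point of index $i$ on $S$ contributes a handle of index $i+1$ (see \cite[Proposition 6.2.1]{GS}).
At height $\frac13$ no handles appear.
At height $\frac23$ a copy of $Q\x I$ is attached along $\partial Q\x I$, which amounts to some $2$-handles and
a $3$-handle.
Thus $Y$ is obtained from a collar on $Y_0$ by attaching handles of index $\ge2$.

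In each $2$-simplex $\sigma$ join every circle of $\sigma_0$ to $\partial\sigma$ by one arc in $\sigma_+$.
We take these arcs to be disjoint from each other and from the disks in which $\sigma$ meets the $2$-handles
of $N_+$.
They cut $\sigma_+$ into a single disk.
Let $G$ be the union of $L$, $K_0$ and all these arcs.
It is a connected graph in $R$.
Since $L$ lies in a ball and the circles of $K_0$ are null-homotopic in $N_0$, the graph $G$ is null-homotopic
in $R$.

Now $V'_+$ is the union of a regular neighborhood $W\subset R$ of $G$ and one $2$-handle for each $2$-simplex.
The manifold $W$ is obtained from a collar on $V'_0$ by adding $0$- and $1$-handles.
Hence $W$ collapses to $V'_0\cup\Lambda$ for some graph $\Lambda\subset\partial W$ which meets $V'_0$ only in
vertices of degree one, lying in $\partial V'_0$.
By general position in the $3$-manifold $\partial W$ we may assume that $\Lambda$ misses the $2$-handles of $V'_+$.
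Then $\Lambda\subset\partial V'\cap\partial Y$.

By the handle decomposition of $Y$ found above, there is a polyhedron in $Y\but Y_0$ of dimension $\le2$,
meeting $\partial Y$ in dimension $\le1$, such that the complement of its open regular neighborhood is
a collar on $Y_0$.
(It is the union of the extended cocores.)
By general position in $\partial Y$ we may assume that it misses $\Lambda$.
Then $\Lambda$ lies in the boundary of that collar.
Regard the collar as $Y_0\x I$ pinched along $\partial Y_0$, and let $E$ be the union of its fibers which meet
$\Lambda$.
This is a curtain.

The polyhedron $W\cup E$ lies in $R$ and collapses both to $G$ and to $V'_0\cup E_0$.
So $V'_0\cup E_0$ is connected and is null-homotopic in $R$, hence in $N_0$.
Moreover, a small regular neighborhood of $W\cup E$ in $M_+$ is a regular neighborhood of
$V'_0\cup E_0\subset\Sigma$, and therefore is a collar on $N'_0$.
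Since $N'_+$ is obtained from it by attaching $2$-handles, we get (A3) and hence (A2).
\end{proof}

\begin{theorem}\label{splitting}
Let $X$ be a cell-like subset of a PL $n$-manifold $M$, $n\ge4$, and let $U$ be an open neighborhood of $X$.
Then there exist a closed hypersurface $\Sigma$ bounding a compact submanifold $M_+\subset U$,
a compactum $X'\subset U$, and a homeomorphism $M\but X\to M\but X'$ fixed outside $U$, such that
\begin{enumerate}
\item $X'_-$, $X'_0$ and $X'_+$ are cell-like;
\item each of $X'_-$ and $X'_+$ is the intersection of a decreasing sequence of compact polyhedra which
collapse to dimension $\le n-3$;
\item if $n=4$, then some neighborhood of $X'_0$ in $\Sigma$ embeds in $\R^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{spine} there are connected $m$-dimensional complexes $K^j$, $j\ge1$, each with two regular
neighborhoods $P^j\subset U$ and $O^j\subset\Int P^j$, such that $P^{j+1}$ lies in $\Int O^j$ and is
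null-homotopic there, and $\bigcap P^j=X$.
Let $\Sigma$ be the middle level of the collar between $\partial O^1$ and $\partial P^1$, and let $M_+$ be
the side which contains $O^1$.
Then $M_+$ has a handle decomposition with handles of index $\le n-2$.
Dually, it is obtained from a collar on $\Sigma$ by attaching handles of index $\ge2$.
So $(P^1,O^1)$ is admissible.

We construct homeomorphisms $g_j$ of $M$ such that the pairs $(N^j,V^j):=\big(g_j(P^j),g_j(O^j)\big)$ are
admissible, starting from $g_1=\id$.
Given $g_j$, apply Lemmas \ref{tidy} and \ref{curtain} to $(N^j,V^j)$ and $g_j(K^{j+1})$.
We get a homeomorphism $h$ with support in $\Int N^j$ and a pair $(N',V')$ of regular neighborhoods of
$hg_j(K^{j+1})$.
By the uniqueness of regular neighborhoods we may assume that $hg_j$ takes $(P^{j+1},O^{j+1})$ onto $(N',V')$.
Let $g_{j+1}=hg_j$.

Let $X'=\bigcap N^j$.
Since $g_{j+1}=g_j$ outside $P^j$, the $g_j$ converge on $M\but X$ to a homeomorphism onto $M\but X'$, which is
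fixed outside $U$.
Each $N^{j+1}=g_{j+1}(P^{j+1})$ is null-homotopic in $N^j=g_{j+1}(P^j)$, so $X'$ is cell-like.
Each $N^{j+1}_0$ is nonempty and null-homotopic in $N^j_0$, so $X'_0$ is cell-like.
Collapsing a cell-like subset to a point does not change the shape of a compactum (see \cite{MS}),
and $X'_\pm/X'_0$ is a retract of $X'/X'_0$.
Hence $X'_\pm$ is cell-like too.
Assertions (2) and (3) follow from parts (3) and (4) of Lemma \ref{curtain}.
\end{proof}

\section{Shrinking to an arc}\label{shrink}

We need three classical results.
In all of them $n\ge4$.

\smallskip
{\it The cellularity criterion} (McMillan \cite{Mc} for $n\ge5$, Freedman \cite{Fr} for $n=4$).
A cell-like subset $A$ of a PL $n$-manifold is cellular provided that each neighborhood $U'$ of $A$ contains
a neighborhood $U''$ such that all loops in $U''\but A$ are null-homotopic in $U'\but A$.

\smallskip
{\it The product theorem} (Edwards--Miller \cite{EM} and Pixley--Eaton \cite{PE} for $n=4$;
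Cannon \cite{Ca} and Edwards \cite{Ed} for $n\ge5$; see also \cite{D1}).
Let $A$ be a cell-like subset of an $(n-1)$-manifold $\Sigma$; if $n=4$, assume that some neighborhood of $A$
embeds in $\R^3$.
Then $(\Sigma/A)\x\R$ is a manifold.

\smallskip
{\it The approximation theorem} (Siebenmann \cite{Si} for $n\ge5$, Quinn \cite{Q1} for $n=4$).
Let $f\colon M_1\to M_2$ be a proper surjection between $n$-manifolds whose point-inverses are cell-like,
and let $d$ be a metric on $M_2$.
Then for each continuous $\varepsilon\colon M_1\to(0,\infty)$ there is a homeomorphism $h\colon M_1\to M_2$ such
that $d\big(f(x),h(x)\big)<\varepsilon(x)$ for all $x$.

\begin{theorem}\label{shrinking}
Let $X$ be a cell-like subset of a topological $n$-manifold $M$, $n\ge4$, and let $U$ be an open neighborhood
of $X$.
Then there exist an arc $\alpha\subset U$ and a homeomorphism $M\but X\to M\but\alpha$ which is fixed outside
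a compact subset of $U$.
In particular, $M/X$ is homeomorphic to $M/\alpha$.
\end{theorem}

\begin{proof}
A small connected open neighborhood of $X$ is noncompact and null-homotopic in $M$.
So it has a PL structure, by \cite{KS} for $n\ge5$ and by \cite{Q1} for $n=4$.
Thus we may assume that $M$ is PL.
After replacing $U$ by a smaller neighborhood with compact closure, it suffices to find a homeomorphism fixed
outside $U$.
Let $\Sigma$ and $X'$ be given by Theorem \ref{splitting}.

Cut $M$ along $\Sigma$ and insert a collar:
\[M^*=M_-\cup(\Sigma\x[0,1])\cup M_+,\qquad X^*=X'_-\cup(X'_0\x[0,1])\cup X'_+,\]
where $M_-$ is attached along $\Sigma\x0$ and $M_+$ along $\Sigma\x1$.
Let $U^*$ be the complement in $M^*$ of $M\but U\subset M_-$.
The manifolds $M_+$ and $M_+\but X'_+$ have collared boundaries $\Sigma$ and $\Sigma\but X'_0$.
So there are homeomorphisms $M^*\cong M$ and $M^*\but X^*\cong M\but X'$, each of which is the identity on
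the negative side.

The disjoint cell-like sets $X'_-$ and $X'_+$ are cellular in $M^*$.
Indeed, given an open neighborhood $U'$ of $X'_\pm$, let $U''$ be a smaller one which is null-homotopic in $U'$.
Let $\gamma$ be a loop in $U''\but X'_\pm$.
By Theorem \ref{splitting}(2), $X'_\pm$ lies in a regular neighborhood, contained in $U'\but\gamma$,
of a polyhedron of dimension $\le n-3$.
By general position a null-homotopy of $\gamma$ in $U'$ can be pushed off this polyhedron, and then off its
regular neighborhood.
So the cellularity criterion applies.
Let $M^{**}$ be obtained from $M^*$ by collapsing each of $X'_-$ and $X'_+$ to a point.
By cellularity there is a homeomorphism $M^{**}\cong M^*$ fixed outside $U^*$ (see \cite{Br}, \cite{D1}).

Define $p\colon X^*\to[0,1]$ by $p(X'_-)=0$, $p(X'_0\x t)=t$ and $p(X'_+)=1$.
Let $Z=M^*\cup_p[0,1]$ be the adjunction space and $q\colon M^*\to Z$ the quotient map.
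Then $q$ is proper and has cell-like point-inverses.
The set $\beta=q(X^*)$ is an arc, and $q$ identifies $M^*\but X^*$ with $Z\but\beta$.
The interior of $\beta$ lies in the open subset $(\Sigma/X'_0)\x(0,1)$ of $Z$, which is a manifold by the product
theorem.
Hence $Z\but\partial\beta$ is a manifold.

Apply the approximation theorem to the restriction
\[q\colon U^*\but(X'_-\cup X'_+)\to q(U^*)\but\partial\beta,\]
using a metric on $Z$ and taking for $\varepsilon(x)$ half the distance from $q(x)$ to the complement of
$q(U^*)\but\partial\beta$.
The resulting homeomorphism extends by means of $q$ to a homeomorphism $M^{**}\cong Z$.
We have obtained homeomorphisms
\[Z\cong M^{**}\cong M^*\cong M,\]
all fixed on $M\but U$.
Let $\alpha$ be the image of $\beta$ under their composition.
Then $\alpha\subset U$, and
\[M\but X\cong M\but X'\cong M^*\but X^*=Z\but\beta\cong M\but\alpha\]
by homeomorphisms fixed on $M\but U$.
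\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Let $Y$ be the given generalized manifold.
By Quinn's resolution theorem \cite{Q2}, a connected generalized $n$-manifold, $n\ge4$, which contains a manifold
point is the image of an $n$-manifold under a proper map with cell-like point-inverses.
So there is such a map $f\colon M\to Y$.
Using the approximation theorem as above, we may assume that $f$ is a homeomorphism over the complement of
the finite set of non-manifold points.
Now apply Theorem \ref{shrinking} in disjoint neighborhoods of the preimages of these points.

(b) The one-point compactification of $S^n\but\alpha$ is $S^n/\alpha$.
It is a finite-dimensional cell-like image of $S^n$, and so is a generalized manifold homotopy equivalent to
$S^n$ (see \cite{La}).
Conversely, if the one-point compactification of a manifold has these properties, then by the proof of (a)
the manifold is the complement of an arc in a closed $n$-manifold homotopy equivalent to $S^n$.
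The latter is homeomorphic to $S^n$ by the topological Poincar\'e conjecture in dimensions $\ge4$.
\end{proof}

\section{The Whitehead continuum}\label{three}

To complete the proof of Theorem \ref{thB}, we record how the three-dimensional case follows from Knoblauch's
theorem \cite{Kn}: an arc in $\R^3$ which is the intersection of a nested sequence of solid tori is cellular.

\begin{proposition}
Let $X\subset\R^3$ be the Whitehead continuum.
Then $\R^3\but X$ is not homeomorphic to the complement of an arc in $\R^3$.
\end{proposition}

\begin{proof}
We have $X=\bigcap T_j$, where the $T_j$ are solid tori and each $T_j\but\Int T_{j+1}$ is the exterior of
the Whitehead link.
Both boundary tori of this exterior are $\pi_1$-injective.
So the end of $\R^3\but X$ at $X$ is not simply connected.

Suppose that $\varphi\colon\R^3\but X\to\R^3\but\alpha$ is a homeomorphism, where $\alpha$ is an arc.
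Since the unbounded end of $\R^3\but\alpha$ is simply connected, $\varphi$ takes the end at $X$ to the end
at $\alpha$.
Hence the sets $C_j=\alpha\cup\varphi(T_j\but X)$ are nested compact neighborhoods of $\alpha$, bounded by
bicollared tori, with intersection $\alpha$.
If $C_k$ is not a solid torus, then it is the exterior of a nontrivial knot.
In this case its boundary is $\pi_1$-injective, and by the Seifert--van Kampen theorem $\pi_1(C_k)$ injects
in $\pi_1(C_1)$.
This is impossible for large $k$, since then $C_k$ is null-homotopic in $C_1$.
So $\alpha$ is the intersection of a nested sequence of solid tori, and is cellular by Knoblauch's theorem.
But then the end of $\R^3\but\alpha$ at $\alpha$ is simply connected, which is a contradiction.
\end{proof}

\end{document}
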